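\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\conf}{conf}
\DeclareMathOperator{\Teich}{Teich}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\tV}{\widetilde V}
\newcommand{\tS}{\widetilde\Sigma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\title{Circle patterns and the Weil--Petersson form in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies Delaunay circle patterns with prescribed intersection angles on complex projective surfaces of genus at least two. We prove Lam's conjecture that the Weil--Petersson form is non-degenerate on the space of such patterns. We further show that it is a K\"ahler form for the complex structure induced from Teichm\"uller space. The proofs split one Hermitian form into local terms of known sign.
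\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ with a triangulation $\mathcal T=\{V,E,F\}$, where loops and multiple edges are allowed. A \emph{Delaunay angle structure} is a function $\Theta:E\to[0,\pi)$ with three properties:
\begin{itemize}
\item[\textbf{(A1)}] The sum of $\Theta$ around each vertex is $2\pi$.
\item[\textbf{(A2)}] The edges with $\Theta>0$ cut $\Sigma$ into discs.
\item[\textbf{(A3)}] The sum of $\Theta$ along a simple contractible dual cycle exceeds $2\pi$, unless the cycle encloses exactly one vertex.
\end{itemize}
A \emph{circle pattern} with angles $\Theta$ is a function $X:E\to\C^*$ with $\arg X=\Theta$ whose values $X_1,\dots,X_m$ around each vertex, taken clockwise, satisfy
\begin{itemize}
\item[\textbf{(C1)}] $X_1X_2\cdots X_m=1$,
\item[\textbf{(C2)}] $X_1+X_1X_2+\cdots+X_1X_2\cdots X_m=0$.
\end{itemize}
Geometrically, $X$ defines a complex projective structure on $\Sigma$ in which the circumcircles of adjacent faces meet at the angles $\Theta$. If the positively oriented faces $pqr$ and $qps$ share the edge $pq$, their developed vertices satisfy
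\begin{equation}\label{E-cr}
X_{pq}=-\frac{(z_r-z_p)(z_s-z_q)}{(z_p-z_s)(z_q-z_r)}.
\end{equation}
We denote the set of these patterns by $P(\Theta)$. It is non-empty by a theorem of Bobenko and Springborn~\cite{BS}, and this is the only role of \textbf{(A3)}. A circle packing together with its dual circles is a pattern with $\Theta\in\{0,\pi/2\}$. Passing to the underlying conformal structure gives a map
\[\conf:P(\Theta)\to\Teich(\Sigma).\]

The space $P(\Theta)$ carries a natural closed $2$-form. In the notation of \eqref{E-cr}, define $D:\C^E\to\C^E$ by
\[(Da)_{pq}=a_{rp}-a_{qr}+a_{sq}-a_{ps}.\]
This operator is skew-symmetric, and its kernel consists of the functions $a_{pq}=b_p+b_q$. Hence its image is the space $W$ of edge functions with zero sum around each vertex, and
\begin{equation}\label{E-omega}
\omega(Da,x)=\sum_{e\in E}a_ex_e
\end{equation}
is a non-degenerate skew form on $W$. The real part $W_\R=W\cap\R^E$ is the Teichm\"uller space of the punctured surface $\Sigma\setminus V$ in shear coordinates, and $2\omega$ is Penner's expression~\cite{Pen} for its Weil--Petersson form. We pull $\omega$ back to $P(\Theta)$ by the embedding $X\mapsto\log|X|$.

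The study of these spaces goes back to Kojima, Mizushima and Tan~\cite{KMT1,KMT2}, who conjectured that $\conf$ is a homeomorphism for packings. Schlenker and Yarmola~\cite{SY} proved that $\conf$ is proper. Bonsante and Wolf~\cite{BW} showed that the space of packings is a manifold of dimension $6g-6$, and Schlenker~\cite{Sch} extended this to Delaunay patterns. Lam~\cite{Lam1} proved that $\omega$ agrees on $P(\Theta)$ with the pullback of Goldman's form from the space of projective structures. He conjectured that it is non-degenerate for every $g\geq2$ \cite[Conjecture~B]{Lam1}, and treated tori in~\cite{Lam2} by means of the discrete Laplacian. On the sphere, David and Eynard~\cite{DE} found a K\"ahler form on the space of positions of the vertices, later identified with the Weil--Petersson form in~\cite{CDE}. Both of these settings have an affine structure in the background, which does not exist on $\Sigma$.

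A related construction appears in the work of Ba, Hu and Sun~\cite{BHS}, which builds on Nie's use of total geodesic curvature~\cite{Nie}. They attach to each face three mutually tangent arcs and their orthogonal circle, compute variations on bigons, and obtain a definite global form by adding local terms. Similar configurations occur in the projective setting. There is no background metric here, and we work with the Hermitian form
\begin{equation}\label{E-H}
H(x,y)=\frac{1}{2i}\,\omega(x,\overline y),\qquad H(x):=H(x,x)=-\omega(\re x,\im x).
\end{equation}

We prove Lam's conjecture in the following stronger form.

\begin{theorem}\label{T-main}
Let $\Theta$ be a Delaunay angle structure on a closed oriented triangulated surface of genus $g\geq2$. Then:
\begin{itemize}
\item[($i$)] $P(\Theta)$ is a real analytic manifold of dimension $6g-6$, and $\omega$ is non-degenerate at each of its points.
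\item[($ii$)] The map $\conf$ is a local diffeomorphism, and $\omega$ is a K\"ahler form for the complex structure pulled back from $\Teich(\Sigma)$.
\end{itemize}
\end{theorem}

\begin{remark}
The manifold property is known from~\cite{BW,Sch}, and our argument recovers it. We neither use nor address the global conjecture of Kojima, Mizushima and Tan. The theorem rests on two inequalities: $H$ is positive when the vertices move on a fixed projective surface, and negative when the projective structure changes over a fixed marked Riemann surface. The first extends the positivity of David and Eynard to higher genus. The second adapts an integration by parts of Scannell and Wolf~\cite{SW}, whose relevance to circle patterns was suggested in~\cite{SY}.
\end{remark}

\textbf{Organization.} Section~2 describes the empty discs at a vertex and the effect of deleting one vertex. Section~3 adds these local contributions and proves Theorem~\ref{T-main}($i$). Section~4 proves Theorem~\ref{T-main}($ii$) and a counterpart for polyhedral surfaces with prescribed metric. One technical lemma is proved in the appendix.

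\section{Disc configurations}

We fix $X\in P(\Theta)$ and first recall how its projective structure is built. For a face $f=pqr$, let $\Delta_f\subset\CP$ be the closed round disc whose boundary passes through $z_p,z_q,z_r$ in positive order. Let $T_f$ be the ideal triangle with these vertices in the hyperbolic metric of $\Delta_f$. Its sides are three mutually tangent arcs, and $\partial\Delta_f$ is their orthogonal circle.

Let $f'=qps$ be the face across $e=pq$. We normalize
\begin{equation}\label{E-norm}
z_p=0,\qquad z_q=\infty,\qquad z_r<0 .
\end{equation}
Then $X_e=-z_r/z_s$, and the sides of $T_f$ and $T_{f'}$ joining $p$ to $q$ bound the bigon
\[B_e=\{\pi/2-\Theta_e\leq\arg z\leq\pi/2\}.\]
Gluing all the triangles and bigons gives a projective structure on $\Sigma\setminus V$.

Now put a vertex $p$ at $\infty$, and let $w_1,\dots,w_m$ be the positions of the adjacent vertices in clockwise order about $p$. Formula \eqref{E-cr} becomes
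\begin{equation}\label{E-link}
X_j=\frac{w_{j+1}-w_j}{w_j-w_{j-1}}.
\end{equation}
By \textbf{(C1)}, \textbf{(C2)} and \textbf{(A1)}, the $w_j$ run once counterclockwise around a convex polygon with exterior angles $\Theta_j$. Near $\infty$, the triangles are half-strips over its sides and the bigons are sectors at its vertices. They tile a punctured neighbourhood of $\infty$, so the structure extends over $V$.

Let $\tS$ be the universal cover of $\Sigma$, with deck group $\Gamma$ and vertex set $\tV$. A \emph{lift} of a subset of $\CP$ is a continuous section of the developing map over it, or the image of such a section. Two lifts of a connected set which agree at one point agree everywhere. A \emph{disc} is a lift of a closed round disc, and an \emph{open disc} is a lift of an open round disc. A disc always extends to a lift of a slightly larger round disc. For $A\subset\tV$, a disc or open disc is \emph{$A$-empty} if its interior misses $A$.

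The following facts are of a standard kind. We prove them in the appendix.

\begin{lemma}\label{L-disc}
The following statements hold:
\begin{itemize}
\item[($i$)] For each face $f$ of $\tS$, the round disc $\Delta_f$ lifts to a $\tV$-empty disc containing $T_f$.
\item[($ii$)] An open disc which contains only finitely many points of $\tV$ is the interior of a disc.
\end{itemize}
\end{lemma}

For each $p\in\tV$ we choose a projective coordinate $\zeta_p$ vanishing at $p$, with $\zeta_{\gamma p}\circ\gamma=\zeta_p$ for $\gamma\in\Gamma$. We put $w_p=1/\zeta_p$ and regard it as a developing map of $\tS$. A set $A\subset\tV$ is \emph{cofinite} if $\tV\setminus A$ is finite.

\begin{lemma}\label{L-star}
Let $A$ be cofinite and $p\in A$. There is a convex polygon $\Pi=\Pi_p(A)$ with non-empty interior in the $w_p$-plane such that:
\begin{itemize}
\item[($i$)] $\CP\setminus\operatorname{int}\Pi$ has a lift through $p$. The corners of $\Pi$ lift to points of $A$, and the lift of $\CP\setminus\Pi$ meets $A$ only in $p$.
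\item[($ii$)] The $A$-empty discs with $p$ on the boundary are the lifts of the closed half-planes which miss $\operatorname{int}\Pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Closed half-planes are understood to contain $\infty$. For each angle $t$, let $h(t)$ be the infimum of the numbers $c$ for which $\{\re(e^{-it}w_p)\geq c\}$ lifts through $p$ to an $A$-empty disc. Every large $c$ qualifies. Also $h(t)>-\infty$, because $\C$ does not embed holomorphically in $\tS$. By Lemma~\ref{L-disc}($ii$), the half-plane with $c=h(t)$ lifts to a disc $\Delta(t)$. Its boundary contains a point of $A\setminus\{p\}$, since otherwise we could decrease $c$.

The intersection of two closed half-planes is connected and contains $\infty$. So the lifts $\Delta(t)$ agree on overlaps. As all of them are $A$-empty, each point of $A\setminus\{p\}$ on $\partial\Delta(t)$ develops into
\[\Pi=\{w\in\C\mid \re(e^{-it'}w)\leq h(t')\text{ for all }t'\}.\]
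Thus $h$ is the support function of the compact convex set $\Pi$, and is continuous. For $t'$ near $t$, the disc $\Delta(t')$ therefore lies in a slight enlargement of $\Delta(t)$. By compactness, these lifts form a continuous lift of $\CP\setminus\operatorname{int}\Pi$.

The sphere itself has no lift, so $\operatorname{int}\Pi\neq\emptyset$. The lift is compact and hence contains finitely many points of $A$. Every supporting line of $\Pi$ passes through one of them, so $\Pi$ is their convex hull, with $p$ omitted. Both statements follow.
\end{proof}

A \emph{face of $A$} is an $A$-empty disc with at least three points of $A$ on its boundary. We view it as an oriented polygon with these points as vertices. Two points of $A$ are \emph{neighbours in $A$} if they lie on the boundary of more than one $A$-empty disc. By Lemma~\ref{L-star}, the faces at $p$ correspond to the sides of $\Pi_p(A)$, and the neighbours of $p$ correspond to its corners. By Lemma~\ref{L-disc}($i$), $\Pi_p(\tV)$ is the polygon in \eqref{E-link}.

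We identify a function $u:\tV\to\C$ with the velocities $u_p\,\partial/\partial\zeta_p$. For points with distinct developed images, put
\begin{equation}\label{E-a}
a_{pq}=-u_pw_p(q)-u_qw_q(p),\qquad
\beta(pqr)=\im\big(\overline{a}_{pq}a_{qr}+\overline{a}_{qr}a_{rp}+\overline{a}_{rp}a_{pq}\big).
\end{equation}
Thus $\beta(pqr)$ is twice the signed area of the triangle with vertices $a_{pq},a_{qr},a_{rp}$. It is alternating in $p,q,r$ and is a Hermitian form in $u$.

We record an invariance property. If $\zeta_p=z-z_p$ for one projective coordinate $z$, then
\begin{equation}\label{E-quot}
a_{pq}=\frac{u_p-u_q}{z_p-z_q}.
\end{equation}
Changing the coordinates $\zeta_p$ while keeping the velocities changes $a_{pq}$ by a term $b_p+b_q$. Adding a M\"obius vector field $m(z)\partial_z$ to the velocities has the same kind of effect, because the difference quotient of a quadratic polynomial is $(m'(z_p)+m'(z_q))/2$. If only $b_p$ is non-zero, then $\beta(pqr)$ changes by $\im\big(\overline b_p(a_{pq}-a_{rp})\big)$, and these terms cancel around $p$. Hence \emph{the sum of $\beta$ over a finite $2$-cycle is unchanged by both operations}.

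Let $A$ be cofinite. We triangulate each face of $A$ by diagonals and add $\beta$ over all the triangles. For finitely supported $u$, the sum has the form
\[\langle M(A)u,u\rangle=\sum_{p,q\in\tV}M_{pq}(A)\,\overline u_pu_q\]
with a Hermitian matrix $M(A)$.

To describe its entries, consider $p\neq q$ with distinct developed images and fix a coordinate with $z_p=0$ and $z_q=\infty$. Let $J_{pq}$ be the set of $t\in\R/2\pi\mathbb Z$ for which $\{t\leq\arg z\leq t+\pi\}$ lifts to a disc through $p$ and $q$. Let $N_{pq}(t)$ be the finite set of points of $\tV$ in the interior of this disc.

\begin{lemma}\label{L-entry}
The entry $M_{pq}(A)$ vanishes unless $p,q\in A$. It also vanishes if $p\neq q$ have the same developed image. In the remaining cases,
\begin{equation}\label{E-entry}
M_{pp}(A)=2\area\Pi_p(A),\qquad
M_{pq}(A)=c_{pq}\int_{J_{pq}}\mathbf 1\big[N_{pq}(t)\cap A=\emptyset\big]\,e^{2it}\,dt,
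\end{equation}
where $c_{pq}$ does not depend on $A$. The sum of $\beta$ over the lifted faces of $\mathcal T$ also has the matrix $M(\tV)$.
\end{lemma}

\begin{proof}
The vanishing statements are clear. The triangles at $p$ are $pq_jq_{j-1}$, where the points $w_j=w_p(q_j)$ run counterclockwise around $\partial\Pi_p(A)$ and include all corners. The coefficient of $|u_p|^2$ is therefore $\sum_j\im(\overline w_{j-1}w_j)=2\area\Pi_p(A)$.

Expanding \eqref{E-a}, the mixed term of $\beta(pqr)$ in $u_p$ and $u_q$ is
\[\im\Big(\overline u_pu_q\big(\overline{w_p(q)}\,w_q(p)-k(r)\big)\Big),\qquad
k(r)=\overline{\big(w_p(r)-w_p(q)\big)}\,\big(w_q(r)-w_q(p)\big).\]
So two triangles $pqr$ and $qps$ give $M_{pq}=(k(s)-k(r))/2i$. Now $w_p-w_p(q)$ is a constant multiple of $1/z$, and $w_q-w_q(p)$ is a constant multiple of $z$. Hence $k(r)$ is a constant multiple of $e^{2i\arg z_r}$.

If $p$ and $q$ are neighbours, the $A$-empty discs through them form the interval of $t$ between these two faces, and \eqref{E-entry} follows by integration. Otherwise there is at most one such disc and the integral is zero. The entry is then zero as well: either $pq$ is in no triangle, or it is a diagonal and $k(r)=k(s)$. The same computation applies to the lifted faces of $\mathcal T$.
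\end{proof}

The next lemma is the monotonicity property behind Theorem~\ref{T-main}($i$). The planar formula \eqref{E-DE} in its proof is the source of positivity in~\cite{DE}.

\begin{lemma}\label{L-delete}
Let $A$ be cofinite and $o\in A$, and put $C=M(A)-M(A\setminus\{o\})$. Then:
\begin{itemize}
\item[($i$)] $C$ depends only on $o$ and its neighbours in $A$. It is a finite sum of positive semidefinite matrices, each supported on four points.
\item[($ii$)] If $\langle Cu,u\rangle=0$, then $u$ agrees with a M\"obius vector field at $o$ and at all neighbours of $o$ in $A$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in the coordinate $w=w_o$. Let $q_1,\dots,q_m$ be the corners of $\Pi=\Pi_o(A)$ in counterclockwise order. There are three kinds of faces of $A\setminus\{o\}$.
\begin{itemize}
\item[($a$)] The disc does not contain $o$. These are exactly the faces of $A$ which do not have $o$ as a vertex.
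\item[($b$)] The disc has $o$ on its boundary. These arise from the faces of $A$ at $o$ with at least four vertices, by cutting off the triangle $oq_jq_{j-1}$.
\item[($c$)] The disc has $o$ in its interior, so it is the exterior of a Euclidean circle. By Lemma~\ref{L-star}, it occurs exactly when the circle encloses $\Pi$ and passes through at least three corners.
\end{itemize}
The polygons spanned by the corners in ($c$) form the farthest-point Delaunay subdivision of $\Pi$. They tile $\Pi$, being the projections of the upper faces of the convex hull of the points $(w(q_j),|w(q_j)|^2)$. As faces they are oriented clockwise. Subdividing them into counterclockwise triangles $\tau$, we obtain
\[\langle Cu,u\rangle=\sum_j\beta(oq_jq_{j-1})+\sum_\tau\beta(\tau).\]

This is a sum over a finite $2$-cycle. We may therefore subtract the M\"obius field $u_o\,\partial/\partial\zeta_o$ and use the coordinate $w-w(q_j)$ at $q_j$. Then $a_{oq_j}=0$ for all $j$, and the first sum vanishes.

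On $\tau$, interpolate the new velocities by $\lambda w+\mu_\tau\overline w+\nu$. By \eqref{E-quot}, a side with direction $e^{i\vartheta}$ has $a=\lambda+\mu_\tau e^{-2i\vartheta}$. If $\gamma_1,\gamma_2,\gamma_3$ are the angles of $\tau$, this gives
\begin{equation}\label{E-DE}
\beta(\tau)=|\mu_\tau|^2\sum_{k=1}^3\sin2\gamma_k=4|\mu_\tau|^2\sin\gamma_1\sin\gamma_2\sin\gamma_3 .
\end{equation}
The number $\mu_\tau$ is a complex linear function of $u_o$ and the values of $u$ at the vertices of $\tau$, which proves ($i$). If every $\mu_\tau$ vanishes, the interpolating functions are complex affine. Those of adjacent triangles agree at two points and hence coincide. This proves ($ii$).
\end{proof}

\section{Motions of vertices}

In this section we prove Theorem~\ref{T-main}($i$). The idea is to apply Lemma~\ref{L-delete} to all the vertices of $\tS$, one after another. Since $\Gamma$ is not amenable, exhaustion by finite sets leaves boundary terms which are not negligible. We use a $\Gamma$-invariant order instead, and exchange sums as in the mass transport principle~\cite{BLPS}.

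Let $W_X\subset W$ be the space of $x=d\log X$ satisfying the linearizations of \textbf{(C1)} and \textbf{(C2)}. A function $u\in\C^V$ lifts to $\Gamma$-invariant velocities, and \eqref{E-a} then defines $a\in\C^E$. By \eqref{E-cr} and \eqref{E-quot}, moving the vertices with these velocities changes $\log X$ at the rate $x^u=Da$. Such motions preserve \textbf{(C1)} and \textbf{(C2)}, so
\[U=\{x^u\mid u\in\C^V\}\subset W_X .\]
Collecting the terms of \eqref{E-omega} by faces gives $H(Da)=\sum_{f\in F}\beta(f)$. Hence, by Lemma~\ref{L-entry},
\begin{equation}\label{E-HM}
H(x^u)=\sum_{p\in\tV/\Gamma}\ \sum_{q\in\tV}M_{pq}(\tV)\,\overline u_pu_q .
\end{equation}

The following symplectic reading of \textbf{(C2)} goes back to Lam~\cite{Lam1}.

\begin{lemma}\label{L-orth}
The differential on $W$ of the left side of \textbf{\textup{(C2)}} at $p$ is a non-zero multiple of $\omega(x^u,\cdot)$, where $u$ is the indicator function of $p$. In particular, $W_X$ is the $\omega$-orthogonal complement of $U$ in $W$.
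\end{lemma}

\begin{proof}
By \eqref{E-link}, $X_1\cdots X_j=(w_{j+1}-w_j)/(w_1-w_0)$, with indices modulo $m$. Up to the factor $1/(w_1-w_0)$, the differential is
\[\sum_j(x_1+\cdots+x_j)(w_{j+1}-w_j)=-\sum_jx_jw_j,\]
where we used $\sum_jx_j=0$. This equals $\omega(x^u,x)$ by \eqref{E-omega} and \eqref{E-a}.
\end{proof}

We now extend $M$ to an arbitrary $A\subset\tV$. Choose finite sets $\Lambda_k$ increasing to $\tV$, and put $A^{(k)}=A\cup(\tV\setminus\Lambda_k)$. We define $M(A)$ as the entrywise limit of $M(A^{(k)})$.

The diagonal entries are non-negative and non-increasing in $k$ by Lemmas~\ref{L-entry} and~\ref{L-delete}. Their limit is the infimum of $M_{pp}(A')$ over the cofinite sets $A'\supset A$, which is monotone in $A$. Since each $N_{pq}(t)$ is finite, the other entries converge by dominated convergence, and they are still given by Lemma~\ref{L-entry}. The limit is thus independent of the $\Lambda_k$, and so it is $\Gamma$-equivariant.

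Let $\Gamma'\subset\Gamma$ be a subgroup of finite index. The group $\Gamma$, and hence $\Gamma'$, has a total order invariant under left multiplication~\cite{RW}. We list the $\Gamma'$-orbits in $\tV$ in any order, and order each orbit by identifying it with $\Gamma'$. This gives a $\Gamma'$-invariant total order on $\tV$. For $o\in\tV$, put
\[C^o=M(\{p\mid p\leq o\})-M(\{p\mid p<o\}).\]

\begin{lemma}\label{L-sum}
For $u\in\C^V$, each series $\langle C^ou,u\rangle$ converges absolutely and is non-negative, and
\[[\Gamma:\Gamma']\,H(x^u)\geq\sum_{o\in\tV/\Gamma'}\langle C^ou,u\rangle .\]
\end{lemma}

\begin{proof}
By Lemma~\ref{L-delete}($i$), $C^o$ is an entrywise limit of sums of positive semidefinite matrices supported on four points. So it is positive semidefinite on finitely supported vectors, and
\begin{equation}\label{E-abs}
\sum_{p,q}|C^o_{pq}|\,|u_p|\,|u_q|\leq4\sum_pC^o_{pp}|u_p|^2 .
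\end{equation}
Indeed, \eqref{E-abs} holds for each four-point matrix by the Cauchy--Schwarz inequality. For finitely supported $u$ it passes to sums and limits, and the general case follows by monotone convergence.

We claim that
\begin{equation}\label{E-tel}
\sum_{o\in\tV}C^o_{pp}\leq M_{pp}(\tV),\qquad \sum_{o\in\tV}C^o_{pq}=M_{pq}(\tV)\quad(p\neq q).
\end{equation}
The inequality holds for every finite partial sum, because $M_{pp}$ is monotone and non-negative. For the equality, we may assume that $p$ and $q$ have distinct images. Fix $t\in J_{pq}$ and consider
\[\chi_t(A)=\mathbf 1\big[p,q\in A,\ N_{pq}(t)\cap A=\emptyset\big].\]
It depends only on the intersection of $A$ with a finite set. Its increments along the order therefore add up to $\chi_t(\tV)-\chi_t(\emptyset)=\chi_t(\tV)$, and at most two of them are non-zero. Integrating against $c_{pq}e^{2it}dt$ proves the claim.

Now consider the series
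\[\sum_{(o,p,q)\in\tV^3/\Gamma'}C^o_{pq}\,\overline u_pu_q .\]
As $\Gamma'$ acts freely, we may choose orbit representatives for either $o$ or $p$. By \eqref{E-abs} and \eqref{E-tel}, the sum of the absolute values is at most $4\sum_{p\in\tV/\Gamma'}M_{pp}(\tV)|u_p|^2<\infty$. With representatives for $o$, the series equals $\sum_o\langle C^ou,u\rangle$, and each term is non-negative by truncation. With representatives for $p$, it is at most $[\Gamma:\Gamma']H(x^u)$ by \eqref{E-tel} and \eqref{E-HM}.
\end{proof}

\begin{lemma}\label{L-pos}
We have $H(x^u)>0$ for every non-zero $u\in\C^V$.
\end{lemma}

\begin{proof}
Lemma~\ref{L-sum} gives $H(x^u)\geq0$. Suppose that $H(x^u)=0$.

Let $o$ and $o'$ be neighbours in $\tV$. Let $K$ consist of the vertices of the faces of $\tV$ at $o$ and of the faces of $\tV\setminus\{o\}$ at $o'$. Surface groups are residually finite~\cite{Hem}, so we can choose $\Gamma'$ such that the points of the finite set $K$ lie in different orbits. We list $\Gamma'o$ last and $\Gamma'o'$ just before it.

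The set $\{p\mid p\leq o\}$ contains $K$, so its cofinite supersets have the same faces at $o$ as $\tV$. The set $\{p\mid p\leq o'\}$ contains $K\setminus\{o\}$ but not $o$. Its cofinite supersets which omit $o$ have the same faces at $o'$ as $\tV\setminus\{o\}$. By Lemma~\ref{L-delete}($i$),
\[C^o=M(\tV)-M(\tV\setminus\{o\}),\qquad C^{o'}=M(\tV\setminus\{o\})-M(\tV\setminus\{o,o'\}).\]
Both forms vanish at $u$ by Lemma~\ref{L-sum}.

We apply Lemma~\ref{L-delete}($ii$) to the first one. Since $o$ was arbitrary, for every $p\in\tV$ there is a M\"obius field $m_p$ which agrees with $u$ at $p$ and its neighbours in $\tV$. The second form gives a M\"obius field $m'$ which agrees with $u$ at $o'$ and its neighbours in $\tV\setminus\{o\}$. These include all former neighbours except $o$, so at least two of them. A M\"obius field is determined by its values at three points, and hence $m'=m_{o'}$.

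Let $r,o,o'$ be consecutive vertices of a face of $\tV$. Turn its disc slightly about $r$ and $o'$ so that $o$ enters the interior. No other vertex enters, so $r$ and $o'$ are neighbours in $\tV\setminus\{o\}$. Thus $m_o$ and $m_{o'}$ agree at $r$, $o$ and $o'$, and they are equal.

The graph of neighbours in $\tV$ is connected by \textbf{(A2)}, so all the $m_p$ are one field $m$. Since $u$ is invariant, $m$ descends to a holomorphic vector field on $\Sigma$. It vanishes because $g\geq2$, and therefore $u=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T-main}($i$)}]
For $u\neq0$, Lemma~\ref{L-pos} and \eqref{E-H} give
\[\omega(\re x^u,\re x^{iu})=-\omega(\re x^u,\im x^u)=H(x^u)>0 .\]
Hence $\re U$ is a subspace of $W_\R$ of dimension $2|V|$ on which $\omega$ is non-degenerate.

The set $P(\Theta)$ is cut out of $W_\R$ by the real and imaginary parts of the equations \textbf{(C2)}. By Lemma~\ref{L-orth}, their differentials span the functionals $\omega(y,\cdot)$ with $y\in\re U$, so they are independent. Thus $P(\Theta)$ is a real analytic manifold of dimension $|E|-3|V|=6g-6$. Its tangent space at $X$ is the $\omega$-orthogonal complement of $\re U$ in $W_\R$. The complement of a symplectic subspace of a symplectic space is symplectic, which completes the proof.
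\end{proof}

\section{K\"ahler structures}

We next vary the projective structure while keeping the Riemann surface and its marked points. Let $\psi$ be a holomorphic quadratic differential on $\Sigma$. Let $v=v(z)\partial_z$ be a holomorphic vector field on $\tS$ with $v'''dz^2=\psi$ in projective coordinates. It is unique up to a M\"obius field. It is the first variation of the developing map when the Schwarzian derivative changes in the direction $\psi$.

Let $x^\psi\in W_X$ be the variation of $\log X$ when each $z_p$ moves with velocity $v(p)$. Then $x^\psi=Da$, where now
\begin{equation}\label{E-apsi}
a_{pq}=\frac{v(p)-v(q)}{z_p-z_q}-\frac{v'(p)+v'(q)}2 .
\end{equation}
This expression is independent of the projective coordinate and vanishes on M\"obius fields. So it is $\Gamma$-invariant.

\begin{lemma}\label{L-neg}
For holomorphic quadratic differentials $\psi$ and $\widehat\psi$, the following statements hold:
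\begin{itemize}
\item[($i$)] $H(x^\psi)<0$ if $\psi\neq0$.
\item[($ii$)] $\omega(x^\psi,x^{\widehat\psi})=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=x^\psi$. For each face $f$, subtract a M\"obius field from $v$ to obtain a field $v_f$ vanishing at the three vertices. Let $\sigma_f$ be the hyperbolic metric of $\Delta_f$, and write its variation under the flow of $v_f$ as $2\varphi_f\sigma_f$. The curvature stays equal to $-1$, so $\nabla^2\varphi_f=2\varphi_f$.

In an upper half-plane coordinate with a vertex at $\infty$, we have $v_f=\lambda z+O(1)$. On $T_f$ this gives $\varphi_f=O(1/y)$ and $\partial_y\varphi_f=O(1/y^2)$, where $y=\im z$. The cusps therefore contribute nothing to Green's formula, and
\begin{equation}\label{E-green}
\mathcal E_f:=\int_{T_f}\big(|\nabla\varphi_f|^2+2\varphi_f^2\big)\,dA=\int_{\partial T_f}\varphi_f\,\partial_n\varphi_f\,ds .
\end{equation}
Here $\partial_n\varphi_f\,ds$ is the variation of the element of total geodesic curvature along the three tangent arcs. We transport this boundary term across the bigons.

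For an edge $e=pq$ with faces $f,f'$, use \eqref{E-norm} and put $\zeta=\xi+i\eta=i\pi/2-\log z$. Then
\[B_e=\{0\leq\eta\leq\Theta_e\},\qquad \sigma_f=\frac{|d\zeta|^2}{\cos^2\eta},\qquad \sigma_{f'}=\frac{|d\zeta|^2}{\cos^2(\eta-\Theta_e)},\]
with $T_f$ below the strip and $T_{f'}$ above it. Write $v_f=G(\zeta)\partial_\zeta$. Since $v_f$ vanishes at $p$ and $q$, the function $G$ has finite limits as $\xi\to\pm\infty$, and its derivatives decay exponentially. We have
\begin{equation}\label{E-jump}
G(+\infty)-G(-\infty)=2a_e,\qquad v_{f'}=(G-x_e)\,\partial_\zeta .
\end{equation}
The first identity is \eqref{E-apsi} for $v_f$, whose derivatives at its zeros $p$ and $q$ are $-G(+\infty)$ and $G(-\infty)$. For the second, $v_f-v_{f'}$ is a M\"obius field vanishing at $p$ and $q$, say $c\,\partial_\zeta=-cz\partial_z$. The field $v_f$ fixes $p,q,r$ and moves $\log z_s$ at the rate $-c$. Since $X_e=-z_r/z_s$, we get $c=x_e$.

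Define
\[I(\eta)=\int_\R\re G'\,\big(\im G-\im G''\big)\,d\xi .\]
Since $\varphi_f=\re G'+\tan\eta\,\im G$, the side $e$ contributes $I(0)$ to \eqref{E-green}. For $f'$ the outward normal is reversed, and $G$ is replaced by $G-x_e$. By \eqref{E-jump}, the contribution is $-I(\Theta_e)+2\re a_e\im x_e$. The Cauchy--Riemann equations and integration by parts in $\xi$ give
\[I'(\eta)=\int_\R\big(|G'|^2+|G''|^2\big)\,d\xi .\]
Summing over the edges, we arrive at
\[\sum_{f\in F}\mathcal E_f+\sum_{e\in E}\int_{B_e}\big(|G'|^2+|G''|^2\big)\,d\xi\,d\eta=2\sum_{e\in E}\re a_e\im x_e=-2H(x).\]
So $H(x)\leq0$. Equality forces $\varphi_f=0$ on $T_f$. Then $v_f$ is a Killing field, hence a M\"obius field, and $\psi=0$. This proves ($i$).

For ($ii$), let $\widehat v_f$ and $\widehat x$ belong to $\widehat\psi$. The holomorphic $1$-form $\psi\,\widehat v_f$ has zero integral around $T_f$. In the coordinate $\zeta$ we have $\psi=(G'''-G')\,d\zeta^2$, and $p$ lies at $\xi=+\infty$. Summing over the faces and using \eqref{E-jump}, we obtain
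\[0=\sum_{e\in E}\int_p^q\psi\,(\widehat v_f-\widehat v_{f'})=\sum_{e\in E}\widehat x_e\int_\R(G'-G''')\,d\xi=2\omega(x,\widehat x).\qedhere\]
\end{proof}

We recall two classical facts; see~\cite{Dum}. The projective structures on $\Sigma$ form a holomorphic affine bundle over $\Teich(\Sigma)$, modelled on the holomorphic quadratic differentials. By the theorem of Hejhal, Earle and Hubbard, the holonomy map from this bundle to the character variety is a local biholomorphism.

\begin{proof}[\textbf{Proof of Theorem \ref{T-main}($ii$)}]
Projective structures with $|V|$ marked points form a complex manifold of dimension $6g-6+|V|$. Near the structure given by $X$, the cross ratios \eqref{E-cr} are holomorphic functions on it. They determine the developed vertices and the holonomy holomorphically, up to a M\"obius transformation, so they define an immersion. By Lemmas~\ref{L-orth} and~\ref{L-pos}, the solutions of \textbf{(C1)} and \textbf{(C2)} near $X$ form a complex manifold of the same dimension. We may therefore identify the two manifolds locally. Then
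\[d\conf:W_X\to T_{\conf(X)}\Teich(\Sigma)\]
is complex linear and surjective. Its kernel is $U+Q$, where $Q$ is the space of all $x^\psi$.

By Lemma~\ref{L-orth}, the $H$-orthogonal complement of $U$ in $W_X$ is
\[N=W_X\cap\overline{W_X}=T_XP(\Theta)\otimes\C .\]
Since $H$ is positive definite on $U$, we have $W_X=U\oplus N$. Let $Q'$ be the projection of $Q$ to $N$. It is the kernel of $d\conf$ on $N$. If $\psi\neq0$ and $x^\psi=x^u+y$ with $y\in N$, Lemmas~\ref{L-pos} and~\ref{L-neg}($i$) give
\[H(y)=H(x^\psi)-H(x^u)<0 .\]
Thus $Q'$ has dimension $3g-3$, and $H$ is negative definite on it. Moreover, $\omega$ vanishes on $Q'$ by Lemmas~\ref{L-orth} and~\ref{L-neg}($ii$).

Since $H(\overline y)=-H(y)$, the form $H$ is positive definite on $\overline{Q'}$. Counting dimensions gives $N=Q'\oplus\overline{Q'}$. Each $x\in T_XP(\Theta)$ is therefore uniquely of the form $y+\overline y$ with $y\in\overline{Q'}$, and $d\conf(x)=d\conf(y)$. It follows that $d\conf$ is an isomorphism on $T_XP(\Theta)$, and that the pulled back complex structure is $Jx=iy-i\overline y$.

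As $\omega$ vanishes on $Q'$ and on $\overline{Q'}$, it is $J$-invariant. Finally,
\[\omega(x,Jx)=-2i\,\omega(y,\overline y)=4H(y)>0\qquad(x\neq0).\]
The form $\omega$ is closed because it has constant coefficients on $W_\R$. Hence it is a K\"ahler form.
\end{proof}

A pattern also describes a locally convex ideal polyhedral surface in $\mathbb H^3$. Its bending angles are $\Theta$, and its induced metric has shear coordinates $\log|X|$. Lam and Lutz~\cite{LL} studied such surfaces with prescribed metric, and proved that for tori the map to Teichm\"uller space is an embedding. Our argument gives a local statement in higher genus. For $\ell\in W_\R$, let $P^*(\ell)$ be the set of solutions of \textbf{(C1)} and \textbf{(C2)} with $\log|X|=\ell$ whose angles $\Theta=\arg X$ lie in $(0,\pi)$ and satisfy \textbf{(A1)}.

\begin{theorem}\label{T-dual}
If $P^*(\ell)$ is non-empty, then it is a manifold of dimension $6g-6$, and $\conf$ is a local diffeomorphism on it. The form $\omega(\dot\Theta_1,\dot\Theta_2)$ is K\"ahler for the pulled back complex structure.
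\end{theorem}

\begin{proof}
The preceding proofs did not use \textbf{(A3)}, so they apply at each $X\in P^*(\ell)$. Now $\log X$ varies in the directions $iW_\R$. The differentials of \textbf{(C2)} and of $\conf$ are complex linear. Hence the equations are again independent, and $T_XP^*(\ell)=i\,T_XP(\Theta)$. The vector $ix$ has $\dot\Theta=x$, and $d\conf(ix)=i\,d\conf(x)$. The statements follow from the proof of Theorem~\ref{T-main}($ii$).
\end{proof}

\section{Appendix}

We use the following theorem of Kulkarni and Pinkall~\cite{KP}, for a simply connected projective surface of hyperbolic conformal type. Every open disc lies in a maximal one. Call a boundary point of its developed image \emph{ideal} if the lift does not extend to it. A maximal open disc has at least two ideal points, and their hyperbolic convex hull is called its \emph{core}. The cores of the maximal open discs partition the surface.

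\begin{proof}[\textbf{Proof of Lemma \ref{L-disc}}]
Let $e$ be a side of $T_f$ and $0\leq\alpha\leq\pi/2$. Let $L(f,e,\alpha)\subset\Delta_f$ be the closed bigon of angle $\alpha$ attached to $T_f$ along $e$. We claim that it has a lift extending that of $e$, and that every point of $\tV$ in this lift develops into $\partial\Delta_f$.

If $\alpha\leq\Theta_e$, the bigon lies in the closure of $B_e$ and the claim is clear. Otherwise, let $f'$ be the face across $e$, with other sides $e'$ and $e''$, and put $\alpha'=\alpha-\Theta_e$. Then $L(f,e,\alpha)$ is the union of $B_e$ and a closed bigon $L'\subset\Delta_{f'}$ of angle $\alpha'$.

In the hyperbolic metric of $\Delta_{f'}$, the bigon $L'$ is a one-sided neighbourhood of the side $e$. Its width depends only on $\alpha'$, and is infinite when $\alpha'=\pi/2$. A point beyond $e'$ is closer to $e'$ than to $e$, and likewise for $e''$. Therefore
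\[L'\subset T_{f'}\cup L(f',e',\alpha')\cup L(f',e'',\alpha').\]
Suppose the claim holds for the last two bigons. The three pieces meet only along sides and vertices, so $L'$ lifts, and its points of $\tV$ develop into $\partial\Delta_{f'}$. If $\alpha'<\pi/2$, these are the endpoints of $e$. If $\alpha'=\pi/2$, then $\Delta_{f'}=\Delta_f$. In both cases the claim holds for $L(f,e,\alpha)$.

By \textbf{(A1)} and \textbf{(A2)}, the dual edges with $\Theta=0$ form a forest in $\Sigma$. Every sufficiently long dual path without backtracking thus has total angle greater than $\pi/2$. So the recursion terminates, and the claim follows. Since $\Delta_f$ is the union of $T_f$ and three bigons of angle $\pi/2$, this proves ($i$).

For ($ii$), note that each circular arc in $B_e$ joining its endpoints is a hyperbolic geodesic of a round disc in $\Delta_f\cup\Delta_{f'}$ through these endpoints. By ($i$), these round discs and the $\Delta_f$ lift to $\tV$-empty discs. Their interiors give maximal open discs in the universal cover of $\Sigma\setminus V$, and their cores cover all the triangles and bigons. By the theorem above there are no other maximal open discs. Hence every $\tV$-empty open disc is relatively compact in $\tS$.

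Now let $s$ be a lift of an open round disc $O$ whose image contains finitely many points of $\tV$, and let $z\in\partial O$. A small open round disc in $O$ tangent at $z$ lifts to a $\tV$-empty open disc. So there are points $z_k\to z$ in $O$ for which $s(z_k)$ converges in $\tS$. Near the limit, the developing map has an inverse defined on a small round neighbourhood of $z$. This neighbourhood meets $O$ in a connected set, on which the inverse agrees with $s$. Thus $s$ extends continuously to every $z\in\partial O$, and its image is the interior of a disc.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHS} T.~Ba, G.~Hu and Y.~Sun, \emph{Circle packings and hyperbolic surfaces of finite type}, arXiv:2307.13572.
\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, \emph{Group-invariant percolation on graphs}, Geom. Funct. Anal. 9 (1999).
\bibitem{BS} A.~I. Bobenko and B.~A. Springborn, \emph{Variational principles for circle patterns and Koebe's theorem}, Trans. Amer. Math. Soc. 356 (2004).
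\bibitem{BW} F.~Bonsante and M.~Wolf, \emph{Projective rigidity of circle packings}, arXiv:2307.08972.
\bibitem{CDE} S.~Charbonnier, F.~David and B.~Eynard, \emph{Local properties of the random Delaunay triangulation model and topological 2D gravity}, arXiv:1701.02580.
\bibitem{DE} F.~David and B.~Eynard, \emph{Planar maps, circle patterns and 2D gravity}, arXiv:1307.3123.
\bibitem{Dum} D.~Dumas, \emph{Complex projective structures}, in Handbook of Teichm\"uller Theory, Vol.~II, Eur. Math. Soc., 2009.
\bibitem{Hem} J.~Hempel, \emph{Residual finiteness of surface groups}, Proc. Amer. Math. Soc. 32 (1972).
\bibitem{KMT1} S.~Kojima, S.~Mizushima and S.~P. Tan, \emph{Circle packings on surfaces with projective structures}, J. Differential Geom. 63 (2003).
\bibitem{KMT2} S.~Kojima, S.~Mizushima and S.~P. Tan, \emph{Circle packings on surfaces with projective structures and uniformization}, Pacific J. Math. 225 (2006).
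\bibitem{KP} R.~S. Kulkarni and U.~Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. 216 (1994).
\bibitem{Lam1} W.~Y. Lam, \emph{Pullback of symplectic forms to the space of circle patterns}, arXiv:2404.17458.
\bibitem{Lam2} W.~Y. Lam, \emph{Space of circle patterns on tori and its symplectic form}, arXiv:2406.06733.
\bibitem{LL} W.~Y. Lam and C.~O.~R. Lutz, \emph{Ideal polyhedral surfaces with prescribed cusped hyperbolic metric and their degeneration}, arXiv:2611.15708.
\bibitem{Nie} X.~Nie, \emph{On circle patterns and spherical conical metrics}, Proc. Amer. Math. Soc. 152 (2024).
\bibitem{Pen} R.~C. Penner, \emph{Weil--Petersson volumes}, J. Differential Geom. 35 (1992).
\bibitem{RW} D.~Rolfsen and B.~Wiest, \emph{Free group automorphisms, invariant orderings and topological applications}, Algebr. Geom. Topol. 1 (2001).
\bibitem{SW} K.~P. Scannell and M.~Wolf, \emph{The grafting map of Teichm\"uller space}, J. Amer. Math. Soc. 15 (2002).
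\bibitem{Sch} J.-M. Schlenker, \emph{Projective rigidity of circle patterns and polyhedral surfaces in hyperbolic ends}, arXiv:2508.15339.
\bibitem{SY} J.-M. Schlenker and A.~Yarmola, \emph{Properness for circle packings and Delaunay circle patterns on complex projective structures}, arXiv:1806.05254.
\end{thebibliography}

\end{document}
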